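# Removable boundary singularities of semilinear elliptic equations in arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study removable boundary sets for (E) $-\Delta u+|u|^{q-1}u=0$, $q>1$, in a bounded domain $\Omega\subset\mathbb R^N$ on which no regularity is imposed. A compact set $K\subset\partial\Omega$ is removable if and only if it is null for a capacity defined by the distance function to $\partial\Omega$ alone. This capacity is comparable to the maximal solution, with constants depending only on $N$ and $q$. We also give a sufficient condition, valid in every domain, in terms of a weighted Wolff potential. It is necessary under a pointwise assumption which covers NTA domains, cusps and wedges of arbitrary opening. In a polyhedron it reduces to the Bessel capacity condition of Marcus and Véron. Finally, we determine the critical exponent of every compact boundary set.

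**Contents**

1. Introduction
2. The diffusion associated with a positive solution
3. Removable singular sets, I: the chain capacity
4. Removable singular sets, II: Wolff potentials
5. The critical value of a compact set
6. Two examples

## 1. Introduction

Let $\Omega$ be an arbitrary bounded domain in $\mathbb R^N$, $N\ge2$, and let $q>1$. Put $q'=q/(q-1)$, $\beta=2/(q-1)$ and $\delta(x)=\operatorname{dist}(x,\partial\Omega)$. We consider the equation
$$-\Delta u+|u|^{q-1}u=0\quad\text{in }\Omega.\tag{1.1}$$
Given a nonempty compact set $K\subset\partial\Omega$, write $d(x)=\operatorname{dist}(x,K)$. A function in $\Omega$ *vanishes off $K$* if it is bounded on $\{d>\epsilon\}$ for every $\epsilon>0$ and tends to zero at every point of $\partial\Omega\setminus K$ outside a polar set. The set $K$ is *removable* if no positive solution vanishes off $K$. In a Lipschitz domain this is the usual notion (see Section 2.1). We denote by $U_K$ the supremum of the nonnegative solutions which vanish off $K$.

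Let $C^m_{s,q'}$ be the Bessel capacity in dimension $m$; for $m=0$, only the empty set is null. If $\Omega$ is of class $C^2$, then $K$ is removable exactly when $C^{N-1}_{2/q,q'}(K)=0$. This is due to Le Gall [LG2] for $q=2$, to Dynkin and Kuznetsov [DK] for $q\le2$, and to Marcus and Véron in general (see [MV1]). Interior singularities had been treated by Baras and Pierre [BP]. Capacitary estimates of $U_K$ were obtained in [MV2] for $C^2$ domains, and in [La, MV3] for general domains when $K$ is the whole boundary.

Marcus and Véron [MV4, Theorems 1.4 and 4.11] solved the problem in a polyhedron. Let $L$ be a face, edge or vertex of codimension $k$. Let $\kappa(L)>0$ be the degree of the positive homogeneous harmonic function which vanishes on the boundary of the corresponding wedge. Their theorem says that $K$ is removable if and only if, for every $L$,
$$s(L):=2-\frac{k+\kappa(L)}{q'}\le0\qquad\text{or}\qquad C^{N-k}_{s(L),q'}(K\cap L)=0.\tag{1.2}$$
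Equivalently, no positive harmonic function in $L^q(\Omega,\rho\,dx)$ vanishes off $K$, where $\rho$ is the first Dirichlet eigenfunction. Ancona and Marcus [AM] showed that, in Lipschitz domains, the latter condition characterizes *conditional* removability, which concerns only solutions having a harmonic majorant.

Here we treat full removability in every bounded domain. The results fall into three groups.

**A.** *A necessary and sufficient condition in every domain.*

Given $x\in\Omega$ and unit vectors $\theta_1,\theta_2,\dots$, define a *chain* by
$$z_0=x,\qquad z_{n+1}=z_n+\tfrac12\delta(z_n)\theta_{n+1}.$$
Let $d\theta$ be the product of the normalized surface measures. A sequence of Borel functions $a_n=a_n(\theta_1,\dots,\theta_n)\in[0,1]$, $n\ge0$, is *admissible* if $\sum a_n\ge1$ for every chain which converges to a point of $K$. The *chain capacity* of $K$ is
$$\mathcal C_x(K)=\inf\Big\{\sum_{n\ge0}\int a_n^{q'}\,\delta(z_n)^{-\beta}\,d\theta:\ (a_n)\text{ admissible}\Big\}.$$
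It depends on $\Omega$ only through $\delta$. Taking suprema of admissible sequences shows that it is countably subadditive.

**Theorem 1.1.** *There is $c=c(N,q)$ such that, for every bounded domain $\Omega$ and every compact $K\subset\partial\Omega$,*
$$c^{-1}\mathcal C_x(K)\le U_K(x)\le c\,\mathcal C_x(K)\qquad\forall x\in\Omega.$$
*In particular, $K$ is removable if and only if $\mathcal C_x(K)=0$ for one, and then for every, $x\in\Omega$.*

**B.** *Wolff potentials and Bessel capacities.*

Fix $x_0\in\Omega$ and put $r_0=\delta(x_0)/10$. Let $G$ be the Green function of $-\Delta$ in $\Omega$ with pole $x_0$. For a finite positive measure $\mu$ on $K$, set
$$\Gamma(y,r)=\int_{\Omega\cap B_r(y)}G\,dx,\qquad W_\mu(\xi)=\int_0^{r_0}\Big(\frac{r^{2q'}\mu(B_r(\xi))}{\Gamma(\xi,6r)}\Big)^{q-1}\frac{dr}r,$$
$$C_W(K)=\sup\Big\{\mu(K):\ \int W_\mu\,d\mu\le\mu(K)\Big\}.$$
By restriction and scaling, $C_W(K)>0$ if and only if $K$ carries a nonzero measure $\mu$ with $W_\mu<\infty$ $\mu$-a.e.

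A point $\xi\in\partial\Omega$ is *negligible* if $\liminf_{r\to0}r^{-N-2q'}\Gamma(\xi,r)<\infty$. It is *tame* if there are a constant $\Lambda$ and a positive harmonic function $H$, vanishing off $\{\xi\}$, such that
$$H(x_0)=1,\qquad H(x)\,\Gamma(\xi,4|x-\xi|)\le\Lambda|x-\xi|^2\quad\forall x\in\Omega.\tag{1.3}$$

**Theorem 1.2.** (a) *In every bounded domain, $U_K(x_0)\le c(N,q)\,C_W(K)$. Thus $C_W(K)=0$ implies that $K$ is removable.*

(b) *If each point of $K$ is tame or negligible, the following are equivalent:*

* (i) *$K$ is removable;*
* (ii) *$C_W(K)=0$;*
* (iii) *no positive harmonic function in $L^q(\Omega,G\,dx)$ vanishes off $K$.*

The hypothesis in (b) involves only the points of $K$, and no uniformity is required. In an NTA domain, in particular a Lipschitz domain, all boundary points are tame.

We say that $\xi$ is *conical* if, near $\xi$, $\Omega$ coincides with a cone $\{\xi+r\theta:r>0,\ \theta\in A\}$. Here $A$ is any nonempty open subset of $S^{N-1}$ with first Dirichlet eigenvalue $\lambda_A>0$. It may be irregular and may have infinitely many components. Let $\kappa(\xi)$ be the positive root of $\kappa(\kappa+N-2)=\lambda_A$.

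**Theorem 1.3.** *Assume that $\Omega$ has Lebesgue density zero at every point of $K$ which is not conical. Then $K$ is not removable if and only if its conical points carry a nonzero finite measure $\mu$ such that*
$$\int_0^1\Big(\frac{\mu(B_r(\xi))}{r^{N+\kappa(\xi)-2q'}}\Big)^{q-1}\frac{dr}r<\infty\qquad\mu\text{-a.e.}\tag{1.4}$$
*Suppose, in addition, that these conical points form a countable union of Borel sets $E_j$, where $E_j$ lies in an affine space of codimension $k_j$ and $\kappa=\kappa_j$ on $E_j$. Then $K$ is removable if and only if, for every $j$, either $s_j:=2-(k_j+\kappa_j)/q'\le0$ or $C^{N-k_j}_{s_j,q'}(E_j)=0$.*

For a polyhedron this is (1.2). Section 6 shows that, in general domains, neither (ii) nor (iii) characterizes removability. So neither condition can replace the one in Theorem 1.1.

**C.** *The critical value.*

Let $\mathcal S(K)$ be the set of continuous subharmonic functions $v\ge0$, $v\not\equiv0$, in $\Omega$ which vanish off $K$. Let $\lambda_v(t)$ be the first Dirichlet eigenvalue of $\{v>t\}$, with $\lambda_v(t)=\infty$ if this set is empty. With the convention $\sup\emptyset=0$, put
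$$q_c(K)=1+\sup_{v\in\mathcal S(K)}\ \liminf_{t\to\infty}\frac{\log\lambda_v(t)}{\log t}.$$
Recall that $K$ is *porous* if, for some $\eta>0$, each ball of radius $r\le1$ contains a ball of radius $\eta r$ disjoint from $K$.

**Theorem 1.4.** *In every bounded domain, $K$ is removable for $q>q_c(K)$ and is not removable for $1<q<q_c(K)$. If $K$ is porous, for instance a point, then*
$$q_c(K)=1+\frac2{\alpha(K)},\qquad\alpha(K)=\inf\{\alpha>0:\ v\le d^{-\alpha}\text{ for some }v\in\mathcal S(K)\}.$$

The two critical exponents of a wedge in [MV4] correspond to a point and to a ball of the edge. The case $q=q_c(K)$ is decided by Theorem 1.1.

Several ideas come from earlier work. For $q=2$, Le Gall [LG1] studied capacities on path space and identified their equilibrium measures with diffusions of the type used in Section 2. The use of the Schrödinger operator $-\Delta+u^{q-1}$ and of the boundary measure that it attaches to $u$ follows [M, AM]. The feedback rule in Lemma 2.3 and Proposition 3.2 comes from control problems with a fuel constraint [S, AJK, KP]. Chains are Muller's walk on spheres [Mu], and $\mathcal C_x$ is modelled on Fuglede's modulus [F]. Wolff potentials and their weighted versions come from [HW, A]. Proposition 5.2 is suggested by the perforated domains of [CM].

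## 2. The diffusion associated with a positive solution

### 2.1. Notation and auxiliary results

The letter $c$ denotes constants depending only on $N$ and $q$, while $C$ may depend on other fixed data. We fix an exhaustion $\{\Omega_m\}$ of $\Omega$ by smooth domains, with $\overline\Omega_m\subset\Omega_{m+1}$. Note that $\beta q=\beta+2=2q'$.

For a suitable $\gamma=\gamma(N,q)$, the function $\Phi_r(x)=\gamma r^{-\beta}(1-|x|^2/r^2)^{-\beta}$ satisfies $\Delta\Phi_r\le\Phi_r^q$ in $B_r(0)$. Let $v\ge0$ satisfy $-\Delta v+v^q\le L^q$ in $D\cap B_r(x)$ and $v\le L$ on $\partial D\cap B_r(x)$, where $D$ is open and $x\in D$. Comparison with $L+\Phi_r(\cdot-x)$ gives the Keller–Osserman estimate
$$v(x)\le L+\gamma r^{-\beta}.\tag{2.1}$$
Polar sets may be ignored in the maximum principle for bounded functions. Therefore
$$U_K\le\gamma d^{-\beta}\le\gamma\delta^{-\beta}.\tag{2.2}$$
In particular, nonnegative solutions satisfy Harnack's inequality on the balls $B_{\delta(x)/2}(x)$, with a constant $c$.

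Under $\mathbb P_x$, let $X$ be Brownian motion with generator $\Delta$, started at $x$. Its exit times from $\Omega$ and $\Omega_m$ are $\zeta$ and $T_m$. Let $v\in\mathcal S(K)$, and let $\sigma$ be a stopping time such that $X$ stays outside a fixed neighborhood of $K$ before $\sigma\wedge\zeta$. Since $X$ avoids polar sets, optional stopping at $\sigma\wedge T_m$ and bounded convergence give
$$v(x)\le\mathbb E_x[v(X_\sigma);\ \sigma<\zeta].\tag{2.3}$$
If $\xi$ is a regular boundary point and $\sigma$ is the exit time from $B_r(\xi)$, then
$$\mathbb P_x(\sigma<\zeta)+\mathbb E_x[\sigma\wedge\zeta]\le C\,\mathbb E_x|X_{\sigma\wedge\zeta}-\xi|^2\to0\quad\text{as }x\to\xi.\tag{2.4}$$
Hence every $v\in\mathcal S(K)$ tends to zero at every regular point of $\partial\Omega\setminus K$. Recall that the irregular points form a polar set.

**Lemma 2.1.** *Let $w\ge0$ be continuous and vanish off $K$. Let $u_m\ge0$ solve $-\Delta u_m+u_m^q=f$ in $\Omega_m$, $u_m=w$ on $\partial\Omega_m$, and suppose that $u_m\to u$ pointwise. If $f$ is bounded on $\{d>\eta\}$, then $u$ is bounded on $\{d>2\eta\}$ and tends to zero at each regular boundary point $\xi$ with $d(\xi)>2\eta$.*

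*Proof.* By (2.1), $u_m\le C$ on $\{d>2\eta\}$. Let $\sigma$ be the exit time from a small ball centered at $\xi$. For $x$ in this ball, Dynkin's formula gives
$$u_m(x)\le\mathbb E_x[w(X_{T_m});\,T_m<\sigma]+C\,\mathbb P_x(\sigma<\zeta)+C\,\mathbb E_x[\sigma\wedge\zeta].$$
The first term tends to zero as $m\to\infty$, by bounded convergence. Now use (2.4). $\square$

**Corollary 2.2.** *If some $w\in\mathcal S(K)$ satisfies $\Delta w\ge w^q$ in the sense of distributions, then $K$ is not removable.*

*Proof.* Take $f=0$. The solutions $u_m\ge w$ increase and are locally bounded by (2.1). Their limit is a positive solution, which vanishes off $K$ by Lemma 2.1. $\square$

### 2.2. The crossing estimate

Let $u$ be a positive solution and $x\in\Omega$. On the space of continuous paths in $\Omega$ with lifetime $\zeta=\lim T_m$, put
$$M_t=u(X_t)\exp\Big(-\int_0^tu^{q-1}(X_s)\,ds\Big),\qquad t<\zeta.$$
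Direct integration shows that, for every path,
$$\int_0^\zeta M_t^{q-1}dt\le\frac1{q-1}.\tag{2.5}$$
Let $\mathbb Q$ be $u(x)$ times the law of the diffusion in $\Omega$ with generator $\Delta+2\nabla\log u\cdot\nabla$, started at $x$. We write $\mathbb Q[\,\cdot\,]$ for the integral with respect to $\mathbb Q$. The drift is locally bounded, so $T_m<\zeta$ $\mathbb Q$-a.s. Under $\mathbb P_x$, $M_{t\wedge T_m}$ is a bounded martingale. By Girsanov's theorem and monotone convergence,
$$\mathbb Q[Y;\ \tau<\zeta]=\mathbb E_x[YM_\tau;\ \tau<\zeta]\tag{2.6}$$
for every stopping time $\tau$ and every $\mathcal F_\tau$-measurable $Y\ge0$.

Let $g\ge0$ be progressively measurable. Let $E$ be any measurable set of pairs (path, time), not necessarily adapted. By (2.6), $\mathbb Q\int_0^\zeta g^{q'}M^{-1}dt=\mathbb E_x\int_0^\zeta g^{q'}dt$. Hölder's inequality therefore gives
$$\mathbb Q\int_0^\zeta1_Eg\,dt\le\Big(\mathbb Q\int_0^\zeta1_EM^{q-1}dt\Big)^{1/q}\Big(\mathbb E_x\int_0^\zeta g^{q'}dt\Big)^{1/q'}.\tag{2.7}$$
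By (2.5), the first factor is at most $c\,u(x)^{1/q}$.

**Lemma 2.3.** *Let $\tau$ be a stopping time and let $r>0$ be $\mathcal F_\tau$-measurable. Let $\sigma$ be the first time in $(\tau,\zeta)$ at which $|X_t-X_\tau|=r$, with $\sigma=\zeta$ if there is none. There is a progressively measurable $g\ge0$, vanishing outside $[\tau,\sigma)$, such that*
$$\int_\tau^\sigma g\,dt=1\quad\mathbb Q\text{-a.s. on }\{\sigma<\zeta\},\qquad\mathbb E_x\Big[\int_\tau^\sigma g^{q'}dt\,\Big|\,\mathcal F_\tau\Big]\le c\,r^{-\beta}\quad\text{on }\{\tau<\zeta\}.$$

*Proof.* For $\tau\le t<\sigma$, put
$$\phi_t=\Phi_r(X_t-X_\tau),\qquad p_t=\exp\Big(-\int_\tau^t\phi_s^{q-1}ds\Big),\qquad g_t=-\dot p_t.$$
Then $g^{q'}=p^{q'}\phi^q$. Since $\Delta\Phi_r\le\Phi_r^q$, Itô's formula shows that
$$p_t^{q'}\phi_t+(q'-1)\int_\tau^tg_s^{q'}ds$$
is a nonnegative local $\mathbb P_x$-supermartingale on $[\tau,\sigma)$, with initial value $\gamma r^{-\beta}$. Fatou's lemma gives the second assertion.

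By the maximal inequality, this process is bounded $\mathbb P_x$-a.s. On $\{\sigma<\zeta\}$ we have $\phi_t\to\infty$ as $t\uparrow\sigma$. Hence $p_t\to0$ and $\int_\tau^\sigma g\,dt=1$. By (2.6), applied at $\sigma$, this also holds $\mathbb Q$-a.s. on $\{\sigma<\zeta\}$. $\square$

**Proposition 2.4.** *If $u$ vanishes off $K$, then $\mathbb Q$-a.s. the limit $Z=\lim_{t\uparrow\zeta}X_t$ exists and belongs to $K$.*

*Proof.* Fix $r>0$. Put $\sigma_0=0$, and obtain $\sigma_{n+1}$ from $\sigma_n$ as in Lemma 2.3. By that lemma and (2.7),
$$\mathbb Q(\sigma_{n+1}<\zeta)\le c\,u(x)^{1/q}\big(r^{-\beta}\,\mathbb P_x(\sigma_n<\zeta)\big)^{1/q'}.$$
The right side tends to zero, because Brownian paths are uniformly continuous on the finite interval $[0,\zeta]$. Thus $\mathbb Q$-almost every path eventually stays in a ball of radius $r$. As $r$ is arbitrary, $Z$ exists.

For $\epsilon>0$, Fatou's lemma, (2.6) and bounded convergence give
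$$\mathbb Q(d(Z)>\epsilon)\le\liminf_m\mathbb E_x[u(X_{T_m});\ d(X_{T_m})>\epsilon]=0.\qquad\square$$

## 3. Removable singular sets, I: the chain capacity

**Proposition 3.1.** *If a positive solution $u$ vanishes off $K$, then $u(x)\le c\,\mathcal C_x(K)$.*

*Proof.* Put $\tau_0=0$. Apply Lemma 2.3 with $\tau=\tau_n$ and $r=\delta(X_{\tau_n})/2$, and call the resulting time and process $\tau_{n+1}$ and $g_n$. Under both $\mathbb P_x$ and $\mathbb Q$ we have $\tau_n<\zeta$ a.s., since the balls involved are relatively compact in $\Omega$. Moreover $\tau_n\uparrow\zeta$. Otherwise the points $z_n=X_{\tau_n}$ would converge inside $\Omega$, which is impossible as $|z_{n+1}-z_n|=\delta(z_n)/2$.

The $z_n$ form a chain. Under $\mathbb P_x$ its directions have law $d\theta$. Under $\mathbb Q$ it converges to a point of $K$, by Proposition 2.4. Given an admissible sequence $(a_n)$, put $g=\sum a_ng_n$. Then $\int_0^\zeta g\,dt=\sum a_n\ge1$ $\mathbb Q$-a.s. The $g_n$ have disjoint supports and $a_n$ is $\mathcal F_{\tau_n}$-measurable, so (2.7) gives
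$$u(x)\le\mathbb Q\int_0^\zeta g\,dt\le c\,u(x)^{1/q}\Big(\sum_n\int a_n^{q'}\delta(z_n)^{-\beta}d\theta\Big)^{1/q'}.\qquad\square$$

**Proposition 3.2.** *There is a nonnegative solution $u$, vanishing off $K$, such that $\mathcal C_x(K)\le c\,u(x)$ for all $x\in\Omega$.*

*Proof.* For $\epsilon>0$, put
$$f_\epsilon=\frac{\epsilon}{\epsilon+d}\,\big(\delta+(d-\epsilon)_+\big)^{-\beta q}.$$
The functions $\epsilon+d$ and $\delta+(d-\epsilon)_+$ are $2$-Lipschitz and not smaller than $\delta$. Consequently
$$c^{-1}f_\epsilon(x)\le f_\epsilon\le cf_\epsilon(x)\quad\text{in }B':=B_{3\delta(x)/4}(x).\tag{3.1}$$
Let $w_\epsilon$ be the increasing limit of the solutions of $-\Delta w+w^q=f_\epsilon$ in $\Omega_m$ with zero boundary data. Since $f_\epsilon\le\delta^{-\beta q}$, (2.1) gives $w_\epsilon\le c\,\delta^{-\beta}$.

As $\epsilon\downarrow0$, $f_\epsilon$ decreases to zero locally uniformly, so $w_\epsilon$ decreases to a solution $u$ of (1.1). Each $f_\epsilon$ is bounded on $\{d>2\epsilon\}$. By Lemma 2.1, applied to each $w_\epsilon$, $u$ vanishes off $K$. It remains to prove that $\mathcal C_x(K)\le c\,w(x)$ for $w=w_\epsilon$.

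In $B'$ we have $-\Delta w+Vw=f_\epsilon$, with $0\le V=w^{q-1}\le c\,\delta(x)^{-2}$. By (3.1) and comparison with the problem having constant potential and source,
$$\delta(x)^2f_\epsilon(x)\le c\,w(x).\tag{3.2}$$
Harnack's inequality with a right-hand side then gives
$$\sup_{B}w\le c\big(w(x)+\delta(x)^2f_\epsilon(x)\big)\le c\,w(x),\qquad B=B_{\delta(x)/2}(x).$$
Let $Tw(x)$ be the mean of $w$ over $\partial B$. As $\Delta w\le w^q$, Green's formula in $B$ yields
$$Tw\le(1+b)w,\qquad b:=c_1\delta^2w^{q-1},\tag{3.3}$$
with $c_1=c_1(N,q)$.

Along a chain, define
$$b_n=b(z_n),\qquad p_0=1,\qquad p_{n+1}=\frac{p_n}{1+b_n},\qquad a_n=p_n-p_{n+1}=b_np_{n+1}.$$
Both $a_n$ and $p_{n+1}$ depend only on $\theta_1,\dots,\theta_n$. On $\{d\le\epsilon\}$ we have $f_\epsilon\ge\frac12\delta^{-\beta-2}$, so $b\ge1/c$ there by (3.2). Hence $p_n\to0$ along every chain converging to a point of $K$, and $(a_n)$ is admissible.

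By (3.3) and the inequality $(1+b)^{q'}\ge1+q'b$,
$$\begin{aligned}\int p_n^{q'}w(z_n)\,d\theta-\int p_{n+1}^{q'}w(z_{n+1})\,d\theta&\ge(q'-1)\int p_{n+1}^{q'}b_nw(z_n)\,d\theta\\&=(q'-1)c_1^{1-q'}\int a_n^{q'}\delta(z_n)^{-\beta}d\theta.\end{aligned}$$
The last equality holds because $b^{q'-1}=c_1^{q'-1}\delta^\beta w$. Summing over $n$ gives $\mathcal C_x(K)\le c\,w(x)$. $\square$

*Proof of Theorem 1.1.* Combine the two propositions, and recall that a nonnegative solution which vanishes at one point is identically zero. $\square$

## 4. Removable singular sets, II: Wolff potentials

### 4.1. The sufficient condition

Let $\tau$ be the hitting time of $\overline B_r(y)$, and suppose that $x_0\notin B_{5r/4}(y)$. Apply Dynkin's formula, up to time $\tau\wedge\zeta$, to a nonnegative cutoff function equal to $1$ on $\overline B_r(y)$ and supported in $B_{5r/4}(y)$. This gives
$$\mathbb P_{x_0}(\tau<\zeta)\le c\,r^{-2}\,\Gamma(y,5r/4).\tag{4.1}$$

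**Proposition 4.1.** *Let $u$ be a positive solution which vanishes off $K$. Let $\mu$ be the image of $\mathbb Q$ under $Z$, with starting point $x_0$. Then $\mu(K)=u(x_0)$ and $\int W_\mu\,d\mu\le c\,u(x_0)$.*

*Proof.* The first assertion follows from Proposition 2.4. For $y\in\mathbb R^N$ and $r<r_0$, put
$$J(y,r)=\mathbb Q\Big[1_{\{|Z-y|<2r\}}\int_0^\zeta1_{\{r\le|X_t-Z|\le7r\}}M_t^{q-1}dt\Big].$$
Suppose that $B_r(y)$ meets $K$, so that $|x_0-y|>9r$. Apply Lemma 2.3 with radius $r$ and with $\tau$ the hitting time of $\overline B_{4r}(y)$. On the event $\{|Z-y|<2r\}$ we have $\tau<\zeta$ and $2r<|X_\tau-Z|<6r$. Hence $\sigma<\zeta$, and $r\le|X_t-Z|\le7r$ for $\tau\le t\le\sigma$.

By (2.7) and (4.1),
$$\mu(B_{2r}(y))\le c\,J(y,r)^{1/q}\big(r^{-2q'}\Gamma(y,5r)\big)^{1/q'}.$$
For $\xi\in B_r(y)$ we have $B_r(\xi)\subset B_{2r}(y)$ and $B_{5r}(y)\subset B_{6r}(\xi)$. It follows that
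$$\int_{B_r(y)}\Big(\frac{r^{2q'}\mu(B_r(\xi))}{\Gamma(\xi,6r)}\Big)^{q-1}d\mu(\xi)\le c\,J(y,r).$$
This is trivially true if $B_r(y)$ misses $K$. Integrate with respect to $r^{-N-1}dy\,dr$. By Fubini's theorem and (2.5),
$$|B_1|\int W_\mu\,d\mu\le c\,|B_2|\,(\log7)\ \mathbb Q\int_0^\zeta M_t^{q-1}dt\le c\,u(x_0).\qquad\square$$

### 4.2. The converse at tame points

The function $\Gamma$ is bounded, and is continuous and positive on $\partial\Omega\times(0,\infty)$. Let $H$ be a positive harmonic function which vanishes off $\{\xi\}$, with $H(x_0)=1$. By (2.3) and (4.1),
$$1\le c\,r^{-2}\,\Gamma(\xi,2r)\sup_{\Omega\cap\partial B_r(\xi)}H,\qquad r\le r_0.\tag{4.2}$$
Consequently (1.3) implies
$$\Gamma(\xi,2r)\le C\,\Gamma(\xi,r)\qquad\forall r>0,\tag{4.3}$$
where $C$ depends on $\Lambda$ but not on $\xi$.

**Proposition 4.2.** *Assume that every point of $K$ is tame or negligible, and that $C_W(K)>0$. Then some positive harmonic function $h\in L^q(\Omega,G\,dx)$ vanishes off $K$.*

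*Proof.* Take $\mu\ne0$ on $K$ with $\int W_\mu\,d\mu<\infty$. If $W_\mu(\xi)<\infty$, then $r^{2q'}\mu(B_r(\xi))/\Gamma(\xi,12r)\to0$ as $r\to0$. By differentiation of measures, $\liminf r^{-N}\mu(B_r(\xi))>0$ for $\mu$-a.e. $\xi$. Thus $\mu$-almost no point is negligible, and $\mu$-almost every point is tame.

For fixed $\Lambda$, the pairs $(\xi,H)$ as in (1.3), with $\xi\in K$, form a compact set for locally uniform convergence of $H$. Indeed, Harnack's inequality gives relative compactness, and (1.3) passes to the limit. The limit vanishes off its pole by (2.3) and (2.4), since (1.3) bounds the functions uniformly away from that pole. Hence the projection $F\subset K$ of this set is compact and admits a Borel section $\xi\mapsto H_\xi$.

Choose $\Lambda$ with $\mu(F)>0$, replace $\mu$ by its restriction to $F$, and put $h=\int H_\xi\,d\mu(\xi)$. This is a positive harmonic function. By dominated convergence, it vanishes off $K$.

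Let $r_j=2^{1-j}\operatorname{diam}\Omega$ for $j\ge0$, and put
$$h_j(x)=\int_{B_{r_j}(x)}\frac{r_j^2\,d\mu(\eta)}{\Gamma(\eta,r_j)},\qquad m_j(\xi)=\frac{r_j^2\,\mu(B_{2r_j}(\xi))}{\Gamma(\xi,24r_j)}.$$
By (1.3), $h\le\Lambda\sum h_j$. If $\xi\in F$, $|x-\xi|<r_j$ and $i\le j$, then $h_i(x)\le Cm_i(\xi)$. To see this, note that each $\eta\in F\cap B_{r_i}(x)$ lies in $B_{2r_i}(\xi)$, and that $\Gamma(\xi,24r_i)\le\Gamma(\eta,26r_i)\le C\Gamma(\eta,r_i)$ by (4.3).

The inequality $(\sum h_j)^q\le q\sum_jh_j(\sum_{i\le j}h_i)^{q-1}$ and Fubini's theorem now give
$$\int_\Omega h^qG\,dx\le C\int\sum_jr_j^2\Big(\sum_{i\le j}m_i\Big)^{q-1}d\mu.$$
Comparison with a geometric series shows that $(\sum_{i\le j}m_i)^{q-1}\le c\sum_{i\le j}(r_i/r_j)m_i^{q-1}$. So the integrand is at most $c\sum_ir_i^2m_i^{q-1}$.

When $4r_i\le r_0$, the $i$-th term is bounded by $c$ times the part of the integral $W_\mu$ taken over $(2r_i,4r_i)$. The finitely many other terms are bounded. Hence
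$$\int_\Omega h^qG\,dx\le C\int(1+W_\mu)\,d\mu<\infty.\qquad\square$$

*Proof of Theorem 1.2.* Since $W_{t\mu}=t^{q-1}W_\mu$, a fixed multiple of the measure in Proposition 4.1 competes in the definition of $C_W(K)$. This proves (a), and with it (ii) $\Rightarrow$ (i). Proposition 4.2 gives (iii) $\Rightarrow$ (ii).

Finally, suppose that (iii) fails for a function $h$. The solutions $u_m$ of (1.1) in $\Omega_m$ with boundary data $\epsilon h$ decrease to a solution $u\le\epsilon h$. Moreover
$$u_m(x_0)\ge\epsilon h(x_0)-\epsilon^q\int_\Omega h^qG\,dx.$$
For small $\epsilon$, $u$ is positive, so (i) fails. $\square$

*Remark.* Let $\Omega$ be an NTA domain and $\omega$ the harmonic measure at $x_0$. Let $H$ be the Martin kernel at $\xi$, and let $y_r$ be a corkscrew point at $\xi$ of scale $r$. For small $r$, the estimates of [JK, Sections 4 and 5] give $G\le CG(y_r)$ in $B_{4r}(\xi)$, $H\le CH(y_r)$ on $\partial B_r(\xi)$, and
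$$H(y_r)^{-1}\approx\omega(B_r(\xi))\approx r^{N-2}G(y_r).$$
Thus $\xi$ is tame and $\Gamma(\xi,r)\approx r^2\omega(B_r(\xi))$. It follows that $K$ is removable exactly when it carries no nonzero measure $\mu$ such that
$$\int_0^1\Big(\frac{\mu(B_r(\xi))}{\omega(B_r(\xi))}\Big)^{q-1}r\,dr<\infty\qquad\mu\text{-a.e.}$$

### 4.3. Cones, wedges and cusps

We use the theorem of Hedberg and Wolff ([HW], [AH, Sections 2.5 and 4.5]) in the following form. For $s>0$, a Borel set $E\subset\mathbb R^m$ satisfies $C^m_{s,q'}(E)>0$ if and only if it carries a nonzero finite measure $\mu$ such that
$$\int_0^1\Big(\frac{\mu(B_r(\xi))}{r^{m-sq'}}\Big)^{q-1}\frac{dr}r<\infty\qquad\mu\text{-a.e.}\tag{4.4}$$
When $sq'>m$, both conditions say that $E\neq\emptyset$. When $s\le0$, no nonzero measure satisfies (4.4), because $\liminf r^{-m}\mu(B_r(\xi))>0$ $\mu$-a.e.

**Lemma 4.3.** *A conical point $\xi$ is tame, and $\Gamma(\xi,r)\approx r^{N+\kappa(\xi)}$ for small $r$. A boundary point at which $\Omega$ has density zero is negligible.*

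*Proof.* Let $\xi=0$ be conical, with $\Omega$ equal to the cone in $B_{2R}$, $R<r_0$. Write $\kappa=\kappa(0)$. In the skew product representation, $X_t/|X_t|$ is a spherical Brownian motion, independent of $|X|$, evaluated at the time $I_t=\int_0^t|X_s|^{-2}ds$.

The spherical motion survives in $A$ up to time $t$ with probability at most $Ce^{-\lambda_At}$. This follows from the $L^2$ decay of the Dirichlet semigroup and the boundedness of the spherical heat kernel at time $1$. Also, $|X_t|^\kappa e^{-\lambda_AI_t}$ is a nonnegative local martingale. If $\sigma$ is the exit time from $B_R$, then for $y\in\Omega\cap B_R$,
$$G(y)\le C\,\mathbb P_y(\sigma<\zeta)\le C\,\mathbb E_ye^{-\lambda_AI_\sigma}\le C|y|^\kappa.$$
Therefore $\Gamma(0,r)\le Cr^{N+\kappa}$.

Let $\varphi\ge0$ be a first eigenfunction of $A$. It is bounded and tends to zero on $\partial A$ outside a polar set. By the skew product, the cone over that set is polar. Let $\chi$ be a radial cutoff function supported in $B_R$ and equal to $1$ near $0$, and put
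$$H_0=\chi\,|x|^{2-N-\kappa}\varphi(x/|x|).$$
Then $\Delta H_0$ is bounded in $\Omega$. Adding its Green potential to $H_0$ gives a harmonic function $H$ which vanishes off $\{0\}$, is bounded below and is unbounded. By the maximum principle, $H>0$. Since $H\le C|x|^{2-N-\kappa}$, a multiple of $H$ satisfies (1.3). The lower bound for $\Gamma$ follows from (4.2).

For the last assertion, recall that the extension of $G$ by zero becomes subharmonic in $\mathbb R^N\setminus\{x_0\}$ after modification on a polar subset of $\partial\Omega$. For small $r$, the mean value inequality gives
$$\sup_{\Omega\cap B_r(\xi)}G\le2^N\frac{|\Omega\cap B_{2r}(\xi)|}{|B_{2r}|}\sup_{\Omega\cap B_{2r}(\xi)}G.$$
At a point of density zero, iteration shows that $G$ vanishes to infinite order. $\square$

*Proof of Theorem 1.3.* By Lemma 4.3, Theorem 1.2(b) applies. As in the proof of Proposition 4.2, a measure with $W_\mu<\infty$ $\mu$-a.e. does not charge the negligible points. At a conical point, $W_\mu$ is finite exactly when the integral in (1.4) is finite. This proves the first assertion.

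A nonzero measure satisfying (1.4) has a nonzero restriction to some $E_j$, and this restriction also satisfies (1.4). Since $N+\kappa_j-2q'=(N-k_j)-s_jq'$, the second assertion follows from (4.4). $\square$

Theorem 1.2(a) and (4.4), with $m=N$, also give a result that needs only an upper bound for $G$.

**Corollary 4.4.** *Let $0\le\kappa<2q'$, and assume that $G(y)=O(|y-\xi|^\kappa)$ as $y\to\xi$, for each $\xi\in K$. If $C^N_{2-\kappa/q',\,q'}(K)=0$, then $K$ is removable.*

*Remark.* The value $\kappa=0$ is always allowed and gives the condition of [BP]. One can take $\kappa=1$ if there is an exterior ball at each point of $K$. By Beurling's estimate, one can take $\kappa=\frac12$ in every bounded simply connected plane domain.

## 5. The critical value of a compact set

Let $D$ be a bounded open set with first eigenvalue $\lambda(D)$. Its torsion function, the solution of $-\Delta\psi=1$ in $W^{1,2}_0(D)$, satisfies $0\le\psi\le c_N/\lambda(D)$, where $c_N$ depends only on $N$ [BC].

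**Proposition 5.1.** *If some $v\in\mathcal S(K)$ satisfies $\int_1^\infty t^{q-2}\lambda_v(t)^{-1}dt<\infty$, then $K$ is not removable.*

*Proof.* For $j\in\mathbb Z$, let $\psi_j$ be the torsion function of $D_j=\{v>2^j\}$, and put $e_j=c_N/\lambda_v(2^j)$. The function $\lambda_v$ is nondecreasing and at least $\lambda(\Omega)$. Hence $S:=\sum_j2^{j(q-1)}e_j$ is finite. Define
$$w_j=\big(e_j(v-2^j)-2^j\psi_j\big)_+\ \text{ in }D_j,\qquad w_j=0\ \text{ in }\Omega\setminus D_j.$$
Since $0\le w_j\le e_j(v-2^j)_+$, the function $w_j$ is continuous. It is subharmonic where it is positive, and so in all of $\Omega$. In $D_{j+1}$ it is positive, and there $\Delta w_j\ge2^j$.

The series $w=\sum2^{j(q-1)}w_j$ converges locally uniformly, and $w\le Sv$. Furthermore
$$\Delta w\ge\sum_j2^{jq}1_{D_{j+1}}\ge(v/4)^q\ge(4S)^{-q}w^q.$$
In particular $w\not\equiv0$. A small multiple of $w$ satisfies the hypothesis of Corollary 2.2. $\square$

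**Proposition 5.2.** *If $K$ is not removable, there are $v\in\mathcal S(K)$ and $C>0$ such that $\lambda_v(t)\ge t^{q-1}/C$ for all $t>0$.*

*Proof.* Let $u$ be a positive solution which vanishes off $K$. Take a locally finite Whitney covering of $\Omega$ by balls $B_i=B_{\ell_i}(y_i)$, with $\ell_i\le\delta(y_i)/2$ and bounded overlap. By Harnack's inequality, $u\approx u_i:=u(y_i)$ in $B_i$. Put
$$\Psi_i(x)=\frac1N\int_{|x-y_i|}^{\ell_i}(\ell_i^Nt^{1-N}-t)\,dt\ \text{ in }B_i,\qquad\Psi_i=0\ \text{ elsewhere}.$$
Then $\Psi_i\ge0$, and $\Psi_i\to\infty$ at $y_i$. Away from $y_i$, it is locally $C^{1,1}$ and $\Delta\Psi_i=1_{B_i}$.

Fix $\epsilon>0$ so small that $\epsilon\sum u_i^q1_{B_i}\le u^q$ and that
$$v=\Big(u-\epsilon\sum u_i^q\Psi_i\Big)_+$$
is not identically zero. This function is subharmonic away from the centers $y_i$ and vanishes near each of them. Since $v\le u$, it belongs to $\mathcal S(K)$.

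Let $P=\sum u_i^{q-1}\Psi_i$. On $\{v>0\}$ we have $uP\le c\sum u_i^q\Psi_i\le cu/\epsilon$, so $P\le C_0:=c/\epsilon$. On $\{v>t\}$ we have $\Delta P\ge u^{q-1}/c\ge t^{q-1}/c$. Thus $z=2C_0-P$ is positive on $\{v>t\}$ and satisfies $-\Delta z\ge t^{q-1}z/C$ there. The existence of this positive supersolution implies $\lambda_v(t)\ge t^{q-1}/C$. $\square$

*Proof of Theorem 1.4.* If $q<q_c(K)$, Proposition 5.1 applies. If $K$ is not removable, Proposition 5.2 gives $q\le q_c(K)$.

Now let $K$ be porous. For small $r$, every cube of side $Cr$ contains a ball of radius $r$ on which $d\ge r$. Poincaré's inequality in these cubes gives $\lambda(\{d<r\})\ge r^{-2}/C$. If $v\in\mathcal S(K)$ and $v\le d^{-\alpha}$, it follows that $\lambda_v(t)\ge t^{2/\alpha}/C$ for large $t$. Hence $q_c(K)\ge1+2/\alpha(K)$.

Conversely, for $1<q<q_c(K)$ there is a positive solution vanishing off $K$. By (2.2), $\alpha(K)\le2/(q-1)$. $\square$

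## 6. Two examples

The examples show that the hypothesis of Theorem 1.2(b) cannot be omitted, for either of the conditions (ii) and (iii).

**Proposition 6.1.** *There is a bounded domain in $\mathbb R^N$ with a boundary point $0$ which is removable for every $q>1$, although $C_W(\{0\})>0$ for $q<\frac{N+1}{N-1}$.*

*Proof.* From $B_2(0)$ remove the disc $\{|x|\le1,\ x_N=0\}$ and the pierced hemispheres
$$\{|x|=r_j,\ (-1)^jx_N\ge0\}\setminus B_{\epsilon_j}((-1)^jr_je_N),\qquad j\ge1.$$
Here $r_1=\frac12$, $r_{j+1}\le r_j/100$ and $x_0=\frac32e_N$. The parameters are chosen inductively.

Given $r_j$, take $\epsilon_j<r_j/2$ so small that Brownian motion from $x_0$ reaches the $j$-th hole before leaving $B_2$ with probability at most $r_j^{\,j}$. A path from $x_0$ to the origin must pass through hole $j$ or hole $j+1$. By (2.2) and (2.3),
$$U_{\{0\}}(x_0)\le\gamma\big(r_j^{\,j-\beta}+r_{j+1}^{\,j+1-\beta}\big)\to0.$$

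The domain $\Omega\setminus\overline B_{r_j/100}$ does not depend on the later choices. Hopf's lemma, applied to its Green function, gives $G\ge\eta_j|x_N|$ on $\{|x|=r_j/2,\ (-1)^jx_N>0\}$, with $\eta_j>0$ independent of those choices. By the maximum principle,
$$G\ge\eta_j|x_N|\big(1-r_{j+2}^N|x|^{-N}\big)\quad\text{for }r_{j+2}<|x|<r_j/2,\ \ (-1)^jx_N>0.$$
Hence $\Gamma(0,r)\ge\eta_jr^{N+1}/c$ for $4r_{j+2}\le r\le4r_{j+1}$. Choose $r_{j+1}$ so that $\eta_j|\log4r_{j+1}|\ge1$. Then $\Gamma(0,r)\ge r^{N+1}/(c|\log r|)$ for all small $r$. The Dirac mass at $0$ therefore has finite Wolff potential when $2q'>N+1$. $\square$

**Proposition 6.2.** *Let $\frac43<q<\frac32$. There is a bounded simply connected plane domain with a boundary point $0$ which is not removable, although no positive harmonic function vanishing off $\{0\}$ belongs to $L^q(G\,dx)$ or to $L^q(\rho\,dx)$.*

*Proof.* Use the conformal coordinates $x=e^{-t}(\cos\theta,\sin\theta)$. Put $t_j=10\,j!$ and $L_j=t_{j+1}-t_j=jt_j$ for $j\ge1$. From the half strip $\{t>0,\ 0<\theta<2\pi\}$ remove the segments
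$$[t_j,t_{j+1}-4]\times\{\pi/4\}\qquad\text{and}\qquad\{t_j\}\times[\pi/4,2\pi].$$
The resulting domain contains the sector $0<\theta<\pi/4$, in which we take $x_0=(1,\pi/8)$. The function $\sinh4t\,\sin4\theta$, extended by zero outside the sector, belongs to $\mathcal S(\{0\})$ and is at most $|x|^{-4}$. By Theorem 1.4, the origin is not removable.

Let $h>0$ be harmonic and vanish off $\{0\}$. Take $j$ large and put $t^*=t_{j+1}-5$. For $t_j\le t\le t^*$, let $m(t)=\sup_{0<\theta<\pi/4}h(t,\theta)$. Each of these cross sections separates $x_0$ and the earlier cross sections from the origin. Hence $m$ is nondecreasing and $m\ge h(x_0)$. By separation of variables, for a fixed large $T$,
$$m(t_j)\le m(t_j+T)\le\tfrac12m(t_j)+Ce^{-4L_j}m(t^*).$$
Thus $m(t^*)\ge e^{4L_j}/C$. Comparison with the Green function of the sector gives $G(t^*,\pi/8)\ge e^{-4t_{j+1}}/C$.

In the coordinates $(t,\theta)$, the geometry near $t=t^*$ is independent of $j$. Apply the Carleson estimate at the flat sides and a Harnack chain around the end of the slit. At $y_j=(t^*,\pi)$ this gives
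$$h(y_j)\ge e^{4L_j}/C,\qquad G(y_j)\ge e^{-4t_j-4L_j}/C.$$
Let $f$ denote $h$ or $G$. By Hopf's lemma, $f(t^*,\theta)\ge C^{-1}f(y_j)\sin\frac47(\theta-\frac\pi4)$ for $\frac\pi4<\theta<2\pi$. In $(t_j,t^*)\times(\frac\pi4,2\pi)$, compare $f$ with a multiple of $\sinh\frac47(t-t_j)\,\sin\frac47(\theta-\frac\pi4)$. We obtain
$$f\ge C^{-1}f(y_j)\,e^{-4L_j/7}\quad\text{on }[t_j+1,t_j+2]\times[3,4].$$
This square has area comparable to $e^{-2t_j}$ in the original variables. Consequently
$$\int_\Omega h^qG\,dx\ge C^{-1}\exp\Big(-6t_j+\frac{24q-32}7\,jt_j\Big)\to\infty.$$
By the maximum principle, $G\le C\rho$ away from $x_0$. Hence $\int h^q\rho\,dx=\infty$ as well. $\square$

## References

[A] D. R. Adams, *Weighted nonlinear potential theory*, Trans. Amer. Math. Soc. 297 (1986).

[AH] D. R. Adams, L. I. Hedberg, *Function Spaces and Potential Theory*, Springer, 1996.

[AM] A. Ancona, M. Marcus, *Positive solutions of a class of semilinear equations with absorption and Schrödinger equations*, J. Math. Pures Appl. 104 (2015); arXiv:1309.2810.

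[AJK] S. Ankirchner, M. Jeanblanc, T. Kruse, *BSDEs with singular terminal condition and control problems with constraints*, arXiv:1305.6541.

[BP] P. Baras, M. Pierre, *Singularités éliminables pour des équations semi-linéaires*, Ann. Inst. Fourier 34 (1984).

[BC] M. van den Berg, T. Carroll, *Hardy inequality and $L^p$ estimates for the torsion function*, Bull. Lond. Math. Soc. 41 (2009).

[CM] D. Cioranescu, F. Murat, *Un terme étrange venu d'ailleurs*, Collège de France Seminar, Vol. II, Pitman, 1982.

[DK] E. B. Dynkin, S. E. Kuznetsov, *Superdiffusions and removable singularities for quasilinear partial differential equations*, Comm. Pure Appl. Math. 49 (1996).

[F] B. Fuglede, *Extremal length and functional completion*, Acta Math. 98 (1957).

[HW] L. I. Hedberg, T. H. Wolff, *Thin sets in nonlinear potential theory*, Ann. Inst. Fourier 33 (1983).

[JK] D. Jerison, C. Kenig, *Boundary behavior of harmonic functions in non-tangentially accessible domains*, Adv. Math. 46 (1982).

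[KP] T. Kruse, A. Popier, *Minimal supersolutions for BSDEs with singular terminal condition and application to optimal position targeting*, arXiv:1504.01150.

[La] D. Labutin, *Wiener regularity for large solutions of nonlinear equations*, Ark. Mat. 41 (2003).

[LG1] J.-F. Le Gall, *Hitting probabilities and potential theory for the Brownian path-valued process*, Ann. Inst. Fourier 44 (1994).

[LG2] J.-F. Le Gall, *The Brownian snake and solutions of $\Delta u=u^2$ in a domain*, Probab. Theory Related Fields 102 (1995).

[M] M. Marcus, *Complete classification of the positive solutions of $-\Delta u+u^q=0$*, J. Anal. Math. 117 (2012); arXiv:1009.3872.

[MV1] M. Marcus, L. Véron, *Removable singularities and boundary traces*, J. Math. Pures Appl. 80 (2001).

[MV2] M. Marcus, L. Véron, *Capacitary estimates of positive solutions of semilinear elliptic equations with absorption*, J. Eur. Math. Soc. 6 (2004).

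[MV3] M. Marcus, L. Véron, *Maximal solutions for $-\Delta u+u^q=0$ in open or finely open sets*, arXiv:0810.1667.

[MV4] M. Marcus, L. Véron, *Boundary trace of positive solutions of supercritical semilinear elliptic equations in dihedral domains*, arXiv:1309.7778.

[Mu] M. E. Muller, *Some continuous Monte Carlo methods for the Dirichlet problem*, Ann. Math. Statist. 27 (1956).

[S] A. Schied, *A control problem with fuel constraint and Dawson–Watanabe superprocesses*, Ann. Appl. Probab. 23 (2013); arXiv:1207.5809.
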